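\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mydef}[theorem]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Rev}{\mathsf{Rev}}
\newcommand{\single}{\textnormal{\textsc{Single}}}
\newcommand{\core}{\textnormal{\textsc{Core}}}
\newcommand{\bench}{\textnormal{\textsc{Bench}}}
\newcommand{\SFP}{\mathrm{SFP}}
\newcommand{\PFP}{\mathrm{PFP}}
\newcommand{\cY}{\mathcal{Y}}

\title{Credible First-Price Auctions Earn a Constant Fraction of\\
Optimal Multi-Item Revenue in Every Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
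We prove that the ordinary simultaneous first-price auction, with either posted entry
fees or posted reserve prices, earns a constant fraction of the optimal Bayesian revenue
in \emph{every} equilibrium, for bidders who are subadditive over independent items. The
fees and reserves depend only on the prior, the auction is static and credible, and the
guarantee extends to no-regret learners. Earlier guarantees modified the auction with
ghost bidders or randomly waived fees, tuned the fees to a given equilibrium, and were
not credible under first-price payments.

For XOS bidders we also remove the entry fee. A first-price package auction with reserve
prices is static, credible and ex-post individually rational, and earns a constant
fraction of the optimum in every equilibrium. Finally, we show that the loss of
truthfulness is unavoidable: in a market with $n$ unit-demand bidders, every
deterministic matching mechanism that is static, credible and strategyproof loses a
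factor $\Omega(\sqrt n)$.
\end{abstract}

\tableofcontents

\section{Introduction}

A seller with many items often just runs a sealed first-price auction for each of them.
This takes one round of communication, and a winner can check her bill against her own
bid. How much revenue does the seller give up, compared with the best Bayesian mechanism?

Some bundling is needed, because selling $m$ items separately can lose a factor
$\Omega(\log m)$ even with one additive buyer \cite{HN17}. The natural remedy is to
announce an entry fee for each bidder and run the first-price auctions among those who
pay. To our knowledge, no multi-bidder revenue guarantee was known for this mechanism.
A bidder's entry decision depends on all of her values, so the bids of entrants are
correlated across items, and the equilibria have no usable description.

Daskalakis, Fishelson, Lucier, Syrgkanis and Velusamy \cite{DFLSV20} identified this
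obstacle and changed the mechanism to avoid it. A bidder who declines her fee is replaced
by a simulated ``ghost'', or else fees are waived with small probability so that she bids
anyway. Items won by absent bidders are thrown away. Competition is then the same as
without fees, and a constant approximation follows for additive bidders. Cai, Chen and Wu
\cite{CCW23} extended the guarantee to subadditive bidders.

Both results have three limitations. First, the fees are computed from an equilibrium of
the auction without fees. Second, the guarantee is for that equilibrium, and covers the
others only under a uniqueness or selection assumption. Third, with first-price payments
the mechanisms are not \emph{credible} in the sense of Akbarpour and Li \cite{AL20}: the
seller gains by quietly selling a discarded item to the runner-up. The credible mechanism
of \cite{DFLSV20}, for regular additive bidders, therefore uses all-pay auctions. It
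still needs ghosts and a focal equilibrium.

We remove all three limitations. Theorem~\ref{thm:main} shows that the unmodified
simultaneous first-price auction, with fees or reserves computed from the prior alone,
earns a constant fraction of the optimal revenue in every Bayes--Nash equilibrium. It
holds for subadditive bidders over independent items, with no regularity assumption, and
the auction is credible. Equilibrium is not even required. The same bound holds for
bidders who learn by minimizing regret, up to half of their total regret.

An entry fee still charges bidders who win nothing, and credibility is cheap when losers
can be charged. Indeed, the optimal mechanism itself becomes credible if each bidder pays
her interim expected payment up front. The closer analogue of the single-item first-price
auction would be static and credible, and would never charge a bidder more than the value
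of what she receives. Theorem~\ref{thm:package} gives such an auction for XOS bidders, a
class that includes additive, unit-demand and submodular bidders. It is the pay-as-bid
package auction with reserve prices, and it too earns a constant fraction of the optimum
in every equilibrium. We know of no earlier auction with these properties, even for
additive bidders.

One may ask whether a truthful auction could do the same. For one item it can. The
trilemma of \cite{AL20} rules out a static, credible and strategyproof auction that is
\emph{exactly} optimal, but posting personal prices and serving the highest accepted one
has all three properties and loses only a constant factor \cite{CHMS10}.
Theorem~\ref{thm:lower} shows that with many items the trilemma survives approximation.
In a unit-demand matching market, strategyproofness costs deterministic static credible
auctions a factor $\Omega(\sqrt n)$.

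We have not optimized constants, and we make no claim about the cost of computing the
fees. Whether Theorem~\ref{thm:package} extends to all subadditive valuations remains
open.

\subsection{Our Techniques: Thresholds and Entry Without Simulation}

We never compare the equilibria with and without fees. In any equilibrium of the real
auction, bidder $i$ faces some distribution of competing bids. It may be arbitrarily
correlated across items, but it is independent of her own type. Her utility from entering
is then bounded below by a subadditive function of her independent item values. Such a
function concentrates. So either she is usually willing to pay a fixed fraction of her
share of the welfare, or the items she wants are expensive. The seller is paid in both
cases, and need not know in advance which case occurs.

This requires a benchmark that does not depend on the equilibrium. We truncate bidder
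$i$'s value for item $j$ at $\tau_i+z_j$, where $\tau$ and $z$ are dual prices of a
fractional matching problem. This one truncation replaces the two rounds of truncation in
\cite{CZ17,CCW23}, and gives a short self-contained upper bound on the optimal revenue.

Two further arguments are needed. A learning bidder might enter only in the rare rounds
in which competition is weak. We show that the bundles she wins must then be expensive on
average. In the package auction, a bidder might insist on very good bundles and rarely be
served. We exclude this with item prices, found by a fixed point, that limit how much
surplus any bundle can give her.

\subsection{Related Work}

Simple truthful mechanisms with entry fees approximate the optimal revenue within a
constant for additive, matroid-rank and XOS bidders \cite{Yao15,CDW16,CM16,CZ17}, and
within $O(\log\log m)$ for subadditive bidders \cite{DKL20}. Hartline, Hoy and Taggart
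\cite{HHT14} bound the equilibrium revenue of first-price auctions in single-parameter
settings, and \cite{RST17} asked for multi-parameter guarantees. The closest works are
\cite{DFLSV20} and \cite{CCW23}. The latter already treats the worst equilibrium of the
auction with reserves and no fees. Its overall constant for first-price auctions, $231$,
is smaller than ours, but applies to a selected equilibrium of the modified mechanism.

We borrow several ideas. Bidding a sample of the competing bids (Lemma~\ref{lem:ffgl}) is
due to Feldman, Fu, Gravin and Lucier \cite{FFGL13}. Setting fees through concentration
of a subadditive utility comes from \cite{RW15,CZ17}, building on \cite{Tal95,Sch03}. Our
benchmark combines the core--tail decomposition \cite{LY13,BILW14}, the discounting
argument of \cite{RW15}, and the separate treatment of a favorite item \cite{CDW16}.
Thresholds of the form $\tau_i+z_j$ appear in prophet inequalities for matchings
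\cite{GW19}. The prices of Lemma~\ref{lem:prices} are related to balanced prices
\cite{FGL15} and to the fixed-point prices of \cite{CCFPW22}. Our learning model is that
of \cite{HST15}, and the package auction is the menu auction of \cite{BW86}.

Credibility has also been studied with cryptographic commitments \cite{FW20}, with a
privately informed seller \cite{BSY25}, and in polymatroid markets \cite{LGT26}. We use
neither commitments nor public randomness.

\section{Preliminaries and Notation}\label{sec:prelims}

There are $n$ bidders and a set $M$ of $m$ items. For $w\in\RR^M$ we write
$w(S)=\sum_{j\in S}w_j$. Bidder $i$ has a type $t_i=(t_{ij})_{j\in M}$, and all $nm$
coordinates are independent. Her value for a bundle $S$ is $v_i(t_i,S)\in[0,H]$, and her
utility is value minus payment. Type spaces are standard Borel and valuations are Borel,
so both discrete and continuous priors are allowed. $\opt$ is the supremum of the
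expected revenue of randomized, Bayesian incentive compatible, interim individually
rational mechanisms.

\begin{mydef}[\cite{RW15}]
A function $g(t,S)$ is \emph{subadditive over independent items} if it depends on $t$
only through $(t_j)_{j\in S}$, and each $g(t,\cdot)$ is monotone and subadditive with
$g(t,\emptyset)=0$. It is \emph{XOS} if, in addition, each $g(t,\cdot)$ is a maximum of
finitely many nonnegative additive functions.
\end{mydef}

Every $v_i$ is assumed subadditive over independent items. If $g$ has this property and
$w\ge0$, then so does
\[
g^w(t,S)=\max_{X\subseteq S}\big(g(t,X)-w(X)\big).
\]
For subadditivity, split $X\subseteq S\cup S'$ into $X\cap S$ and $X\setminus S$. Note
that $g^w(t,\{j\})=(g(t,\{j\})-w_j)^+$.

Let $V_{ij}=v_i(t_i,\{j\})$. For $q\in(0,1]$ let
$r_{ij}(q)=\max\{r\ge0:\Pr[V_{ij}\ge r]\ge q\}$, and put $r_{ij}(0)=H$. This function is
nonincreasing and left-continuous. We write $V_{ij}=r_{ij}(q_{ij})$, where the quantile
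$q_{ij}$ is uniform on $(0,1]$ and is a function of $t_{ij}$. If $V_{ij}$ has atoms, we
arrange this by appending to $t_{ij}$ an independent uniform variable, which strategies
and mechanisms ignore.

\begin{mydef}[Plays and regret]
A \emph{play} of a sealed-bid auction is a joint distribution of types and actions
$(a_1,\dots,a_n)$ in which the types follow the prior and, for each $i$, $a_{-i}$ is
independent of $t_i$. Let $u_i(t_i)$ be bidder $i$'s expected utility given $t_i$. Let
$\bar u_i(t_i)$ be the larger of $u_i(t_i)$ and the supremum, over her actions, of the
expected utility of type $t_i$ against $a_{-i}$. Put
\[
\eps_i(t_i)=\bar u_i(t_i)-u_i(t_i),\qquad \eps_i=\EE[\eps_i(t_i)],\qquad
\eps=\textstyle\sum_i\eps_i .
\]
We call $\eps$ the \emph{regret} of the play and write $\Rev$ for its expected revenue.
\end{mydef}

Every mixed Bayes--Nash equilibrium (BNE) is a play with $\eps=0$. If the auction is
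repeated with fresh types, then a uniformly random round is also a play. With finitely
many types, each running a no-regret algorithm, its regret tends to zero \cite{HST15}.

\begin{mydef}[Credibility \cite{AL20}]
Each bidder observes only her own communication with the seller, her bundle and her
payment. A deviation by the seller is \emph{safe} if every bidder's observation could
always have arisen under the announced rules, for some types of the other bidders. A
mechanism is \emph{credible} if no safe deviation increases expected revenue. It is
\emph{static} if each bidder sends one message, having learned nothing about the others.
\end{mydef}

\section{Revenue Approximation via Pay-as-Bid Auctions}

\subsection{The Two Mechanisms}

Both mechanisms are deterministic and static, and their parameters are announced in
advance. An infinite reserve forbids the corresponding bid.

\begin{algorithm}[htpb]
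\SetAlgoNoLine
\KwIn{Entry fees $e_i\ge0$ and reserves $\rho_{ij}\in[0,\infty]$.}
Each bidder $i$ either stays out, or pays $e_i$ and submits bids $b_{ij}\ge\rho_{ij}$ on
any items she chooses\;
Each item with a bid goes to its highest bidder, who pays her bid. Ties follow any fixed
rule\;
\caption{Simultaneous First-Price Auction $\SFP(e,\rho)$}
\end{algorithm}

\begin{algorithm}[htpb]
\SetAlgoNoLine
\KwIn{Reserves $\rho_i(S)\in[0,\infty]$ for nonempty bundles $S$.}
Each bidder $i$ submits any set of offers $(S,P)$ with $P\ge\rho_i(S)$, at most one per
bundle\;
The seller accepts offers for disjoint bundles, at most one per bidder, with maximum total
price. Ties follow a fixed order on allocations\;
A bidder whose offer $(S,P)$ is accepted is \emph{served}: she gets $S$ and pays $P$. The
others get and pay nothing\;
\caption{Package First-Price Auction $\PFP(\rho)$}
\end{algorithm}

\subsection{Main Theorems}

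\begin{theorem}\label{thm:main}
Let the bidders be subadditive over independent items. There are fees $e$ and reserves
$\rho$, depending only on the prior and with $e=0$ or $\rho=0$, such that every play of
$\SFP(e,\rho)$ satisfies
\[
\Rev\ \ge\ \frac{\opt}{352}-\frac{\eps}{2}.
\]
The auction is credible.
\end{theorem}

\begin{theorem}\label{thm:package}
Let the bidders be XOS over independent items. There are reserves $\rho$, depending only
on the prior, such that every play of $\PFP(\rho)$ satisfies
\[
\Rev\ \ge\ \frac{\opt}{6960}-\frac{\eps}{2}.
\]
The auction is credible and only winners pay. In every BNE, almost surely no bidder pays
more than her value for the bundle she receives.
\end{theorem}

The reserves in Theorem~\ref{thm:package} are simple. Either only single items may be
bid on, or $\rho_i(S)$ is a personal constant plus a sum of anonymous item prices.

For the last theorem, a \emph{matching mechanism} gives each bidder at most one item, and
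only an item of positive value to her. Her payment lies between zero and the value she
receives. It is \emph{strategyproof} if no type gains by acting as another type, whatever
the types of the others.

\begin{theorem}\label{thm:lower}
For every $n\ge2$ there is a market with $n$ unit-demand bidders, $n$ items and i.i.d.\
values in which every deterministic, static, credible and strategyproof matching mechanism
earns at most $2\sqrt n+6$. In the same market some auction $\PFP(\rho)$ acts as a
matching mechanism and earns at least $n/16$ in every BNE.
\end{theorem}

\paragraph{Remark on existence.}
With continuous bids an exact BNE need not exist. Suppose instead that each bid must
exceed its reserve by a nonnegative multiple of an increment $\eta>0$. Bids above $H$ are
weakly dominated, so the action sets are effectively finite. Then a mixed BNE exists
\cite{MW85}, and so do no-regret algorithms. Every deviation used below lies on this grid.
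The only loss is $m\eta$ per bidder in Lemma~\ref{lem:ffgl}. Hence
Theorem~\ref{thm:main} holds with $\eps+nm\eta$ in place of $\eps$, and the other two
theorems hold as stated.

\subsection{Proof Outline}

Let $\cY$ be the set of nonnegative $n\times m$ matrices whose row and column sums are at
most $1/2$, and define
\[
\single=\max_{y\in\cY}\sum_{i,j}y_{ij}\,r_{ij}(y_{ij}).
\]
The maximum is attained because the objective is upper semicontinuous. The first lemma,
proved in Section~\ref{sec:bench}, bounds $\opt$ by quantities that depend only on the
prior.

\begin{lemma}[Revenue Bound via Additive Thresholds]\label{lem:bench}
There are $y\in\cY$, $\tau\in\RR^n_{\ge0}$ and $z\in\RR^M_{\ge0}$ with the following
properties. Define the tail and the truncated valuation of bidder $i$ by
\[
T_i(t_i)=\{j:q_{ij}\le y_{ij}\},\qquad
\hat v_i(t_i,S)=\max_{X\subseteq S\setminus T_i(t_i)}\big(v_i(t_i,X)-z(X)\big),
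\]
and let $\core$ be the expected optimal welfare for the valuations $\hat v_i$. Then:
\begin{enumerate}
\item[(a)] $\hat v_i$ is subadditive over independent items, $\hat v_i\le v_i$, and
$\hat v_i(t_i,\{j\})\le\tau_i$;
\item[(b)] $\sum_i\tau_i+z(M)\le2\,\single$;
\item[(c)] $\opt\le\bench:=2\,\core+2z(M)+3\,\single$.
\end{enumerate}
\end{lemma}

Fix these objects. Let $(S_i^*(t))_i$ be an optimal allocation for the $\hat v_i$, and let
$\core_i=\EE[\hat v_i(t_i,S_i^*(t))]$ be bidder $i$'s share of $\core$. The next three
lemmas are proved in Sections~\ref{sec:reserve}, \ref{sec:fee} and \ref{sec:package},
respectively.

\begin{lemma}[Item reserves]\label{lem:reserve}
There are reserves $\rho_{ij}\in(0,\infty]$ such that $\single\le8\Rev+4\eps$ in every
play of $\SFP(0,\rho)$. The same holds in every play of the package auction with
$\rho_i(\{j\})=\rho_{ij}$ and infinite reserves on larger bundles.
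\end{lemma}

\begin{lemma}[Entry fees]\label{lem:fee}
Let $e_i=\core_i/12$. Every play of $\SFP(e,0)$ satisfies
$\core\le100\Rev+4\sum_i\tau_i+48\eps$.
\end{lemma}

\begin{lemma}[Bundle reserves]\label{lem:package}
For XOS bidders there are reserves $\rho$ such that every play of $\PFP(\rho)$ satisfies
$\core\le2316\Rev+72\sum_i\tau_i+48\eps$.
\end{lemma}

\begin{proof}[Proof of the revenue bounds in Theorems~\ref{thm:main} and \ref{thm:package}]
For Theorem~\ref{thm:main}, if $\single\ge\bench/44$ we use the reserves of
Lemma~\ref{lem:reserve}, and get $\Rev\ge\bench/352-\eps/2$. Otherwise we use the fees of
Lemma~\ref{lem:fee}. By Lemma~\ref{lem:bench}(b),
\[
\bench\le200\Rev+96\eps+19\,\single .
\]
So $\frac{25}{44}\bench\le200\Rev+96\eps$, which gives the same bound.

For Theorem~\ref{thm:package}, use Lemma~\ref{lem:reserve} if $\single\ge\bench/870$.
Otherwise Lemma~\ref{lem:package} gives $\bench\le4632\Rev+96\eps+291\,\single$, so
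$\frac{579}{870}\bench\le4632\Rev+96\eps$. In both cases $\Rev\ge\bench/6960-\eps/2$.
\end{proof}

Lemmas~\ref{lem:fee} and \ref{lem:package} use the following form of subadditive
concentration \cite{Sch03,RW15}.

\begin{lemma}[Concentration]\label{lem:conc}
Let $g$ be subadditive over independent items with $g(t,\{j\})\le\ell$ for all $t$ and
$j$, and let $R\subseteq M$. If $\Pr[g(t,R)\le a]\ge\alpha>0$, then
$\EE[g(t,R)]\le2a+2\ell\log_2(1/\alpha)$.
\end{lemma}

\begin{proof}
Let $A=\{t:g(t,R)\le a\}$ and
$d(t)=\min_{t',t''\in A}|\{j:t_j\notin\{t'_j,t''_j\}\}|$. Talagrand's two-point
inequality for product measures \cite[Theorem 3.1.1]{Tal95} states that
$\EE[2^{d(t)}]\le\Pr[A]^{-2}$. By Jensen's inequality, $\EE[d(t)]\le2\log_2(1/\alpha)$.
Split $R$ into items where $t$ agrees with $t'$, items where it agrees with $t''$, and at
most $d(t)$ others. This gives $g(t,R)\le2a+\ell\,d(t)$.
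\end{proof}

\section{Approximately Optimal Auctions with Plain Entry Fees}\label{sec:fee}

Fix a play of $\SFP(e,0)$; we may assume that its revenue is finite. Let $p_j$ be the
highest bid on item $j$ (zero if there is none), and let $\pi_j=\EE[p_j]$. Let $X_i$ be
the bundle that bidder $i$ wins. Then
\begin{equation}\label{eq:rev}
\Rev=\sum_ie_i\Pr[i\text{ enters}]+\pi(M).
\end{equation}

\begin{lemma}[\cite{FFGL13}]\label{lem:ffgl}
For every type $t_i$ and bundle $X$, we have
$\bar u_i(t_i)\ge\frac12v_i(t_i,X)-\pi(X)-e_i$.
\end{lemma}

\begin{proof}
Let $b$ be the vector of highest bids by the other bidders, with zeros where they do not
bid. It is independent of $t_i$, and $b\le p$. Bidder $i$ draws an independent copy $b'$
of $b$, enters, and bids $b'_j+\eta$ on each $j\in X$. She wins at least
$\{j\in X:b'_j\ge b_j\}$. This set has the same distribution as $\{j\in X:b_j\ge b'_j\}$,
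and the two sets cover $X$. So her expected value is at least $\frac12v_i(t_i,X)$. Her
expected payment is at most $e_i+\pi(X)+m\eta$. Let $\eta\to0$.
\end{proof}

In a BNE, a type with positive utility always enters. In a general play she might enter
rarely. The next lemma shows that the bundles she wins then account for her fee.

\begin{lemma}[Entry Lemma]\label{lem:entry}
Let $\kappa_i(t_i)=\EE[\pi(X_i)\mid t_i]+e_i\Pr[i\text{ enters}\mid t_i]$. If
$\bar u_i(t_i)\ge e_i/2$, then $e_i\le4\kappa_i(t_i)+2\eps_i(t_i)$.
\end{lemma}

\begin{proof}
Condition on $t_i$ and drop it from the notation. Let $x$ be the entry probability and
$c=\EE[\pi(X_i)]$, so that $\kappa_i=c+xe_i$. The claim is clear if $x\ge1/2$, so assume
$x<1/2$.

Lemma~\ref{lem:ffgl} holds for every bundle. Apply it to $X=X_i$ in each realization in
which she enters, and take expectations. Since $X_i=\emptyset$ in the other realizations,
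\[
x\,\bar u_i\ \ge\ \tfrac12\EE[v_i(X_i)]-c-xe_i .
\]
She pays at least $xe_i$ in expectation, so
$\EE[v_i(X_i)]\ge u_i+xe_i=\bar u_i-\eps_i(t_i)+xe_i$. Substituting,
\[
\big(\tfrac12-x\big)\bar u_i\ \le\ c+\tfrac12xe_i+\tfrac12\eps_i(t_i).
\]
With $\bar u_i\ge e_i/2$ this gives $e_i/4\le c+xe_i+\eps_i(t_i)/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:fee}}

Let $f_i(t_i)=\max_X\big(\frac12\hat v_i(t_i,X)-\pi(X)\big)$. This is the value at $M$ of
$(\hat v_i/2)^\pi$, which is subadditive over independent items and is at most
$\tau_i/2$ on single items. Since $\hat v_i\le v_i$, Lemma~\ref{lem:ffgl} gives
$\bar u_i(t_i)\ge f_i(t_i)-e_i$. Recall that $\core_i=12e_i$.

\paragraph{Case 1: $\Pr[f_i\ge3e_i/2]\ge1/2$.}
Lemma~\ref{lem:entry} applies to at least half of the types, and its right-hand side is
nonnegative for all types. So $e_i/2\le4\EE[\kappa_i]+2\eps_i$, that is,
\[
\core_i\le96\,\EE[\kappa_i]+48\eps_i .
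\]

\paragraph{Case 2: $\Pr[f_i\le3e_i/2]\ge1/2$.}
Lemma~\ref{lem:conc} gives $\EE[f_i]\le3e_i+\tau_i=\core_i/4+\tau_i$. Taking $X=S_i^*(t)$
gives $\EE[f_i]\ge\core_i/2-\EE[\pi(S_i^*)]$. So
\[
\core_i\le4\,\EE[\pi(S_i^*)]+4\tau_i .
\]

The bundles $X_i$ are disjoint, and so are the bundles $S_i^*$. By \eqref{eq:rev}, both
$\sum_i\EE[\kappa_i]$ and $\sum_i\EE[\pi(S_i^*)]$ are at most $\Rev$. Summing over the
bidders proves the lemma. \qed

\paragraph{Remark on all-pay auctions.}
This section used only that item payments lie between zero and the bid, and that the
highest bid is paid. So Lemma~\ref{lem:fee} also holds for simultaneous all-pay auctions,
with ``$\ge$'' in \eqref{eq:rev}. The credible mechanism of \cite{DFLSV20} therefore needs
neither ghosts nor a focal equilibrium.

\section{Approximately Optimal Ex-Post Individually Rational Auctions}\label{sec:package}

In this section the bidders are XOS. For prices $w\ge0$ let
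$\Phi_w(R)=\sum_i\EE[\hat v_i^w(t_i,R)]$. This is the total surplus if each bidder could
shop alone in $R$ at prices $w$.

\begin{lemma}[Price Lemma]\label{lem:prices}
There is $w\ge0$ with $w(M)=\Phi_w(M)$ and $w(R)\le\Phi_w(R)$ for all $R\subseteq M$.
\end{lemma}

\begin{proof}
Let $\Gamma(w)$ be the set of $s\ge0$ with $s(M)=\Phi_w(M)$ and $s(R)\le\Phi_w(R)$ for all
$R$. If $v_i(t_i,\cdot)$ is the maximum of additive functions $a$, then
\[
\hat v_i^w(t_i,R)=\max_a\sum_{j\in R\setminus T_i(t_i)}(a_j-z_j-w_j)^+ .
\]
The maximizer for $R=M$ gives a nonnegative additive function that equals
$\hat v_i^w(t_i,\cdot)$ at $M$ and is at most it elsewhere. Select such a function
measurably, for instance the lexicographically smallest. Averaging over $t_i$ and summing
over $i$ shows that $\Gamma(w)\neq\emptyset$.

The set $\Gamma(w)$ is convex and lies in $[0,\Phi_0(M)]^M$. The correspondence has a
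closed graph, because $\Phi_w(R)$ is continuous in $w$. Kakutani's theorem gives
$w\in\Gamma(w)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:package}}

Fix $w$ from Lemma~\ref{lem:prices}, and put $\mu_i=\hat v_i^w$. Explicitly,
\begin{equation}\label{eq:mu}
\mu_i(t_i,R)=\max_{X\subseteq R\setminus T_i(t_i)}\big(v_i(t_i,X)-z(X)-w(X)\big).
\end{equation}
Let $U_i=\EE[\mu_i(t_i,M)]$, so that $\sum_iU_i=w(M)$. Since
$\hat v_i(t_i,S_i^*)\le\mu_i(t_i,M)+w(S_i^*)$, we have
\begin{equation}\label{eq:coreU}
\core\le2\sum_iU_i .
\end{equation}
For a fixed set $K\subseteq M$, let $L_i(K)=U_i-\EE[\mu_i(t_i,M\setminus K)]\ge0$ be the
surplus that $i$ loses when $K$ is removed. By Lemma~\ref{lem:prices},
\begin{equation}\label{eq:loss}
\sum_iL_i(K)=\Phi_w(M)-\Phi_w(M\setminus K)\le w(K).
\end{equation}

We use the reserves
\[
\rho_i(S)=e_i+z(S)+w(S),\qquad e_i=U_i/6 .
\]
Fix a play. Let $K$ be the random set of items sold, $x_i$ the probability that $i$ is
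served, and $L_i=\EE[L_i(K)]$. The reserves and \eqref{eq:loss} give
\begin{equation}\label{eq:revP}
\Rev\ge\sum_i(e_ix_i+L_i).
\end{equation}
We claim that every bidder satisfies
\begin{equation}\label{eq:claim}
U_i\le1158\,e_ix_i+6L_i+36\tau_i+24\eps_i .
\end{equation}
With \eqref{eq:coreU} and \eqref{eq:revP}, this proves the lemma. We may assume
$U_i>36\tau_i$, so in particular $e_i>0$.

\paragraph{Typical types.}
Let $G$ be the set of types with $T_i(t_i)=\emptyset$ and $\mu_i(t_i,M)\le8U_i$. Since
$y\in\cY$, the tail is empty with probability at least $1/2$. By Markov's inequality,
$\Pr[G]\ge3/8$. By \eqref{eq:mu}, a type in $G$ gets utility at most $8U_i$ from any
accepted offer. Hence
\begin{equation}\label{eq:upper}
\EE[\bar u_i(t_i)\,\one\{t_i\in G\}]\le8U_ix_i+\eps_i=48\,e_ix_i+\eps_i .
\end{equation}

\paragraph{A deviation.}
Fix a type $t$ of bidder $i$. Let her offer $(S,\rho_i(S))$ for every nonempty $S$ with
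$v_i(t,S)-\rho_i(S)\ge e_i$. She then gains at least $e_i$ whenever she is served.

Because $a_{-i}$ is independent of $t_i$, we may evaluate this deviation against the
actions $a_{-i}$ of an unconditioned realization of the play. Let $N$ be the event that
$i$ is not served in that realization. On $N$, the accepted offers are optimal among
collections that do not involve $i$, and they use only the items $K$. If also
$\mu_i(t,M\setminus K)>2e_i$, then by \eqref{eq:mu} the deviation contains an offer
disjoint from $K$ at a positive price. Adding this offer beats every collection without
$i$, so she is served. Therefore
\begin{equation}\label{eq:dev}
\bar u_i(t)\ \ge\ e_i\Pr\big[N\text{ and }\mu_i(t,M\setminus K)>2e_i\big]
\qquad\text{for every fixed }t .
\end{equation}

\paragraph{Concluding.}
Call a set $K$ \emph{good} if $L_i(K)\le U_i/6$. For a fixed good $K$, we have
\[
\EE_t[\mu_i(t,M\setminus K)]\ge\tfrac56U_i>4e_i+6\tau_i .
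\]
Lemma~\ref{lem:conc} with $\alpha=1/8$ then shows that
$\Pr_t[\mu_i(t,M\setminus K)\le2e_i]<1/8$. So with probability at least $1/4$, the type
$t$ lies in $G$ and has $\mu_i(t,M\setminus K)>2e_i$.

By Markov's inequality, $\Pr[N\text{ and }K\text{ is good}]\ge1-x_i-6L_i/U_i$. Integrate
\eqref{eq:dev} over $t\in G$, exchange the order of integration, and compare with
\eqref{eq:upper}:
\[
\frac{e_i}{4}\Big(1-x_i-\frac{6L_i}{U_i}\Big)\le48\,e_ix_i+\eps_i .
\]
Multiplying by $24$ and using $U_i=6e_i$ gives \eqref{eq:claim}. \qed

\subsection{Ex-Post Individual Rationality}\label{sec:ir}

In any auction $\PFP(\rho)$, let a bidder delete all offers that exceed her value. Fix the
other bids. If she was unserved, or her accepted offer was not deleted, then the same
allocation is still the first optimal one, and nothing changes. Otherwise her utility
rises from a negative number to a nonnegative one. So in a BNE she pays more than her
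value with probability zero.

\section{Credibility and the Cost of Truthfulness}

\begin{lemma}\label{lem:credible}
The auctions $\SFP(e,\rho)$ and $\PFP(\rho)$ are credible, for all parameters and all
bidder strategies.
\end{lemma}

\begin{proof}
In both auctions, a bidder's own action determines which bundles she may receive and what
she pays for each. A safe deviation must collect every bidder's action, and must give her
one of those bundles at that payment. It cannot influence her action, since she is told
nothing before acting. Among all such feasible outcomes, the announced rule picks one with
the largest total payment. In $\PFP$ this is the definition. In $\SFP$ the fees are fixed
by the actions, and each item goes to its highest bid.
\end{proof}

With Section~\ref{sec:ir}, this gives the remaining claims of Theorems~\ref{thm:main} and
\ref{thm:package}.

\subsection{Proof of Theorem~\ref{thm:lower}}

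Let $v_i(t_i,S)=\max_{j\in S}t_{ij}$. Each $t_{ij}$ equals $1$ with probability $1/n$,
equals $2$ and $4$ with probability $1/n^3$ each, and is $0$ otherwise. Taking
$y_{ij}=1/(2n)$ shows that $\single\ge n/2$. So the package auction of
Lemma~\ref{lem:reserve} earns at least $n/16$ in every BNE. It sells only single items at
positive prices, so by Section~\ref{sec:ir} it acts as a matching mechanism.

Now fix a deterministic, static, credible and strategyproof matching mechanism. At any
type profile, it is safe to give each bidder an outcome (an item or nothing, and a
payment) that her type receives at some profile, provided no item is used twice. Every
profile has positive probability, so no such reassignment can increase the revenue. Write
$\chi_j$ for the $j$th unit vector. We use three facts.

\begin{enumerate}
\item[(F1)] \emph{A type pays the same price whenever it receives a given item.} Otherwise
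the seller could replace the lower price by the higher one.

\item[(F2)] \emph{If some type of $i$ receives $j$ at a price $P<2$ against $t_{-i}$, then
so does type $2\chi_j$, at the same price.} Type $2\chi_j$ can get positive utility by
imitation, so it receives $j$ at a price at most $P$. A lower price would make the first
type imitate it.
\end{enumerate}
Let $\delta=1/\sqrt n$. Call $(i,j)$ \emph{active} if type $2\chi_j$ of bidder $i$ receives
$j$ at some profile, at a price $P_{ij}\in[\delta,1]$.
\begin{enumerate}
\item[(F3)] \emph{If $(i,j)$ is active, $i$ has type $2\chi_j$, and no other bidder
receives $j$, then $i$ receives $j$.} Otherwise the seller could add this sale.
\end{enumerate}

Let $A$ be the number of active pairs. If a type in $\{0,1\}^n$ pays at least $\delta$ for
$j$, then $t_{ij}=1$, the price is at most $1$, and $(i,j)$ is active by (F2). All other
types have total probability at most $2/n^2$ per bidder, and pay at most $4$. Hence
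\begin{equation}\label{eq:lb}
\Rev\le\delta n+A/n+8/n .
\end{equation}

Fix an item $j$. Let $B_j$ be the set of bidders who are active on $j$ and on some other
item. For distinct $b,c\in B_j$, consider the profile in which both have type $2\chi_j$
and everyone else has type $0$. By (F3), exactly one of them receives $j$. We say that she
\emph{beats} the other. At most one member of $B_j$ is unbeaten.

Suppose that $a$ beats $b$ and $b$ beats $c$. We show that $P_{bj}\ge P_{cj}+\delta$. Let
$k\ne j$ be another active item of $b$, and give $b$ the type $t_b=4\chi_j+2\chi_k$.
Bidders not mentioned have type $0$.

First let $c$ have type $2\chi_j$. By acting as $2\chi_j$, bidder $b$ gets utility at least
$3$, more than item $k$ can give her. So $t_b$ receives $j$ at a price at most $P_{bj}$,
and by (F2) the price equals $P_{bj}$. The revenue at this profile is $P_{bj}$.

Next let $a$, instead of $c$, have type $2\chi_j$. If $t_b$ received $j$, she would pay
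$P_{bj}$ by (F1), and then $b$ would beat $a$ by (F2). So she does not receive $j$. By
(F3), acting as $2\chi_k$ gets her $k$ at price $P_{bk}\le1$. Therefore $t_b$ receives $k$,
and by (F2) the price is $P_{bk}$.

So at the first profile the seller can safely sell $k$ to $b$ for $P_{bk}$ and $j$ to $c$
for $P_{cj}$. Credibility gives $P_{bj}\ge P_{bk}+P_{cj}\ge P_{cj}+\delta$.

Thus the beaten members of $B_j$ have prices in $[\delta,1]$ that are pairwise at least
$\delta$ apart, and $|B_j|\le1+1/\delta$. Bidders with exactly one active item contribute
at most $n$ pairs, so $A\le n+n(1+1/\delta)$. By \eqref{eq:lb},
$\Rev\le2\sqrt n+2+8/n\le2\sqrt n+6$. \qed

\medskip
The proof uses the restriction to matching mechanisms. We do not know whether the bound
holds if the seller may also hand out worthless items.

\section{Proof of Lemma~\ref{lem:bench}}\label{sec:bench}

\subsection{Choosing the Thresholds}

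Let $y$ maximize the concave function $\sum_{i,j}\int_0^{y_{ij}}r_{ij}(q)\,dq$ over $\cY$.
The row and column constraints are linear and strictly feasible, so they have Lagrange
multipliers $\tau_i,z_j\ge0$. Each $y_{ij}$ maximizes
$\int_0^x(r_{ij}(q)-\tau_i-z_j)\,dq$ over $x\in[0,1]$. Since $r_{ij}$ is nonincreasing and
left-continuous,
\[
r_{ij}(q)\le\tau_i+z_j\ \text{ for }q>y_{ij},\qquad
r_{ij}(y_{ij})\ge\tau_i+z_j\ \text{ if }y_{ij}>0 .
\]

Whether $j\in T_i(t_i)$ depends only on $t_{ij}$. So
$g(t_i,S)=v_i(t_i,S\setminus T_i(t_i))$ is subadditive over independent items, and so is
$\hat v_i=g^z$. The first inequality above gives $\hat v_i(t_i,\{j\})\le\tau_i$, and
clearly $\hat v_i\le v_i$. This proves (a). Complementary slackness and the second
inequality give
\[
\tfrac12\Big(\sum_i\tau_i+z(M)\Big)=\sum_{i,j}y_{ij}(\tau_i+z_j)
\le\sum_{i,j}y_{ij}\,r_{ij}(y_{ij})\le\single ,
\]
which is (b).

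\subsection{Upper Bounding the Payment of One Type}

Fix a Bayesian incentive compatible, interim individually rational mechanism and a bidder,
whose index we drop. Type $t$ receives a random bundle $S(t)$, pays $p(t)$ in expectation,
and has utility $u(t)\ge0$. Let $x_j(t)=\Pr[j\in S(t)]$. For $V\ge0$ define
\[
h_j(V)=\max\Big\{0,\ \sup_{t'}\big(Vx_j(t')-p(t')\big)\Big\}.
\]
Incentive compatibility, individual rationality and monotonicity give
$u(t)\ge h_j(V_j)$. In particular $h_j$ is finite. It is also nonnegative, convex,
nondecreasing and $1$-Lipschitz. So
\[
h_j(V)=h_j(0)+\int(V-r)^+\,d\nu_j(r)
\]
for a measure $\nu_j$ on $[0,\infty)$ of mass at most $1$.

Let $\Delta_j(t)=\EE[v(t,S(t)\setminus\{j\})]$. Subadditivity gives
$u(t)\le V_jx_j(t)+\Delta_j(t)-p(t)$. The definition of $h_j$ gives
$2V_jx_j(t)-p(t)\le h_j(2V_j)$. Together,
\[
2h_j(V_j)\le2u(t)\le h_j(2V_j)+2\Delta_j(t)-p(t).
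\]
Since $h_j(0)\ge0$ and $(2V-r)^+-2(V-r)^+\le r\,\one\{V\ge r/2\}$, we obtain, for every
item $j$,
\begin{equation}\label{eq:onetype}
p(t)\le2\Delta_j(t)+\int r\,\one\{V_j\ge r/2\}\,d\nu_j(r).
\end{equation}

If the tail $T=T(t)$ is nonempty, apply \eqref{eq:onetype} to an item $j\in T$ with the
largest $V_j$, and use
$\Delta_j(t)\le\EE[v(t,S(t)\setminus T)]+\sum_{l\in T\setminus\{j\}}V_l$. If $T$ is empty,
use individual rationality. In both cases
\begin{align}
p(t)\ \le\ &2\,\EE[v(t,S(t)\setminus T)]
+2\sum_{l\in T}V_l\,\one\{\exists k\in T\setminus\{l\}:V_k\ge V_l\}\notag\\
&+\sum_{j\in T}\int r\,\one\{V_j\ge r/2\}\,d\nu_j(r).\label{eq:three}
\end{align}

\subsection{Summing over Types and Bidders}

Let $R_j=\sup_{r\ge0}r\Pr[j\in T,\ V_j\ge r]$. The last term of \eqref{eq:three} has
expectation at most $2\sum_jR_j$. For the middle term, condition on $t_l$ and take a union
bound over $k$. By independence across items, its expectation is at most
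\[
2\sum_l\Pr[l\in T]\sum_kR_k\ \le\ \sum_kR_k .
\]

Now restore the index $i$. The event $\{j\in T_i,\ V_{ij}\ge r\}$ has probability
$x=\min\{y_{ij},\Pr[V_{ij}\ge r]\}$, and $r\le r_{ij}(x)$ if $x>0$. So
$R_{ij}\le\max_{0\le x\le y_{ij}}x\,r_{ij}(x)$. Since $\cY$ is downward closed,
$\sum_{i,j}R_{ij}\le\single$.

Finally, $v_i(t_i,S\setminus T_i)\le\hat v_i(t_i,S)+z(S)$, and the mechanism allocates
disjoint bundles. So the first terms of \eqref{eq:three} sum in expectation to at most
$2\,\core+2z(M)$. The revenue of the mechanism is therefore at most
$2\,\core+2z(M)+3\,\single$, which proves (c). \qed

\section{Proof of Lemma~\ref{lem:reserve}}\label{sec:reserve}

In this section, $y\in\cY$ is a matrix that attains $\single$. We may assume that
$y_{ij}=0$ whenever $r_{ij}(y_{ij})=0$. Set $\rho_{ij}=r_{ij}(y_{ij})/2$ if $y_{ij}>0$, and
$\rho_{ij}=\infty$ otherwise. Fix a play of either auction. Let $p_j$ be the price paid
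for item $j$ (zero if it is unsold), and let $P_i$ be the total payment of bidder $i$.

Fix $(i,j)$ with $y_{ij}>0$. Consider the deviation in which $i$ bids $\rho_{ij}$ on $j$
and nothing else. Let $\theta$ be the probability that it wins. This does not depend on
$t_i$.

\paragraph{The deviation wins unless revenue is high.}
In any realization of the play, the deviation would win if $\rho_{ij}>p_j+P_i$. In the
simultaneous auction this holds because all competing bids on $j$ are at most $p_j$. In
the package auction, drop the accepted offer of $i$ and the accepted offer for $j$, and add
the new offer. This strictly increases the revenue, so it beats every collection that does
not involve $i$. By Markov's inequality,
\begin{equation}\label{eq:lose}
\rho_{ij}(1-\theta)\le\EE[p_j+P_i].
\end{equation}

\paragraph{Types with one high item.}
Let $G_{ij}$ be the set of types with $q_{ij}\le y_{ij}$ and $q_{ik}>y_{ik}$ for all
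$k\ne j$. Its probability $g_{ij}$ lies in $[y_{ij}/2,\,y_{ij}]$. A type $t_i\in G_{ij}$
has $V_{ij}\ge2\rho_{ij}$, and $V_{ik}\le2\rho_{ik}$ for $k\ne j$.

For such a type, let $x$ be her probability of winning $j$, and let $P'$ be her expected
payment for other items. By subadditivity, each other item she wins adds at most twice its
price to her value. So
\[
u_i(t_i)\le(V_{ij}-\rho_{ij})x+P',\qquad
\bar u_i(t_i)\ge(V_{ij}-\rho_{ij})\theta .
\]
Hence $(V_{ij}-\rho_{ij})(\theta-x)\le P'+\eps_i(t_i)$. The right-hand side is nonnegative
and $V_{ij}-\rho_{ij}\ge\rho_{ij}$, so also $\rho_{ij}(\theta-x)\le P'+\eps_i(t_i)$. Since
$\rho_{ij}x+P'\le\EE[P_i\mid t_i]$, adding \eqref{eq:lose} gives
\[
\rho_{ij}\le\EE[P_i\mid t_i]+\eps_i(t_i)+\EE[p_j+P_i]\qquad\text{for }t_i\in G_{ij}.
\]

\paragraph{Concluding.}
Integrate over $G_{ij}$ and sum over the pairs with $y_{ij}>0$. For each $i$ the sets
$G_{ij}$ are disjoint, and the row and column sums of $(g_{ij})$ are at most $1/2$.
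Therefore
\[
\frac{\single}{4}\le\sum_{i,j}g_{ij}\rho_{ij}
\le\Rev+\eps+\frac12\sum_j\EE[p_j]+\frac12\sum_i\EE[P_i]=2\Rev+\eps ,
\]
which proves the lemma. \qed

\end{document}
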